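\documentclass[reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\dd}{\mathfrak d}
\let\Im\undefined
\let\Re\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Absolutely Continuous Spectrum and GOE Statistics\\ under Generic Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
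\maketitle

\begin{abstract}
Random Schr\"odinger operators are expected to show random matrix level statistics at the energies where their infinite-volume spectrum is absolutely continuous. We prove this for generic boundary conditions, at any strength of the disorder and with no input beyond the spectral type. On cubes in $\Z^d$, if the potential has an arbitrarily small Cauchy component, most boundary conditions near any given one yield GOE statistics at almost every energy of purely absolutely continuous spectrum. The boundary condition is held fixed, and only the potential is averaged. For general independent potentials on any transitive graph, we obtain GOE statistics with boundary conditions determined by the exterior of the finite region. This covers the standard Anderson model on $\Z^d$, and also finite regular trees. In all these cases the eigenfunctions are Gaussian random waves. The boundary conditions are non-local, and the exactly Dirichlet or periodic problem remains open.
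\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{An overview}

The spectral statistics conjecture for operators with homogeneous disorder has two halves. Where the infinite operator is localized, the eigenvalues of its finite restrictions should form a Poisson process on the scale of their mean spacing. Where its spectrum is absolutely continuous (ac), they should behave like those of the Gaussian Orthogonal Ensemble (GOE). Minami \cite{Min} proved the first half on $\Z^d$, in the regime of fractional moment localization.

Aizenman and Warzel \cite{AW06} tested the second half on regular trees, where ac spectrum was known to occur \cite{Kl}. They found Poisson statistics instead, traced this to the boundary of the finite tree, and proposed random regular graphs as a better test. That proposal has now been carried out. GOE statistics holds on random regular graphs of fixed degree \cite{OA1,HHW}, and it persists under weak disorder \cite{OA2}. The existence of ac spectrum on $\Z^d$, $d\ge3$, at weak disorder has also been established \cite{OA3}.

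The GOE results just quoted require small disorder and a local tree structure. They do not deduce the statistics from the spectral type, and they do not apply to $\Z^d$. The closest deduction of that kind known to us is one-dimensional: Avila, Last and Simon \cite{ALS} showed that ac spectrum of an ergodic Jacobi matrix forces equally spaced levels.

We deduce GOE statistics from the spectral type alone, at the price of taking the boundary condition to be generic. Our findings are as follows.
\begin{enumerate}
\item On cubes in $\Z^d$, for potentials with a Cauchy component, purely ac spectrum implies GOE statistics for most boundary conditions near any prescribed one. In the localized regime every boundary condition gives Poisson statistics. Thus one non-random sequence of boundary conditions satisfies both halves of the conjecture.
\item For general independent potentials, on any transitive graph and for any sequence of finite subsets, purely ac spectrum implies GOE statistics for boundary conditions drawn from a measure determined by the exterior. In particular, the finite trees of \cite{AW06} then reflect the ac spectrum of the infinite tree.
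\item In both settings the eigenfunctions are asymptotically independent Gaussian fields.
\end{enumerate}
The boundary conditions in these statements couple distant boundary sites. We do not prove the conjecture for Dirichlet or periodic boundary conditions themselves; see Section~\ref{sec:disc}.

\subsection{The operator and its boundary conditions}

Let $\mathbb G$ be an infinite, connected, vertex-transitive graph of finite degree, with a marked vertex $0$. On $\ell^2(\mathbb G)$ we consider
\[
H=A+V,\qquad G(z)=(H-z)^{-1},
\]
where $A$ is the adjacency operator. We always assume:
\begin{enumerate}
\item[] {\bf Assumption A1:} The real variables $V_x$ are independent, identically distributed, and not almost surely constant.
\end{enumerate}

\begin{definition}
An energy $E\in\R$ is \emph{regular} if $G_{00}(E+i\eta)$ has almost surely a finite limit $G_{00}(E+i0)$ as $\eta\downarrow0$, and
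\begin{equation}\label{eq:reg}
\lim_{\eta\downarrow0}\E[\Im G_{00}(E+i\eta)]=\E[\Im G_{00}(E+i0)]=:\pi n(E)\in(0,\infty).
\end{equation}
\end{definition}

Suppose that the spectrum of $H$ is almost surely purely ac in a Borel set $I$. Then almost every $E\in I$ at which the density of states is positive is regular, and $n(E)$ is that density. Indeed, the average of the singular part of the spectral measure gives no mass to $I$, so its Poisson integral tends to zero almost everywhere on $I$. The average of the ac part has density $\pi^{-1}\E[\Im G_{00}(E+i0)]$.

For a finite set $\Lambda$, let $\partial\Lambda$ consist of its sites with a neighbor outside $\Lambda$. We write $N=|\Lambda|$ and $m=|\partial\Lambda|$. A \emph{boundary condition} is a real symmetric matrix $B$ on $\ell^2(\partial\Lambda)$, extended by zero to $\ell^2(\Lambda)$. It defines the operator
\[
H_\Lambda^B=H_\Lambda+B,\qquad H_\Lambda=\one_\Lambda H\one_\Lambda .
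\]
The Dirichlet, Neumann and periodic conditions on a cube are all of this form. Along a sequence $\Lambda_L$ with $N\to\infty$ we study the point process
\begin{equation}
\mu_L^{E,B}=\sum_j\delta_{N(E_j-E)},
\end{equation}
where $E_j$ are the eigenvalues of $H^B_{\Lambda_L}$. Its law for fixed $B$, when only the potential is random, is denoted by $\mathcal P_L^{E,B}$.

We write $\Sine(n)$ for the law of the bulk limit of the GOE, scaled to intensity $n$. Point configurations carry the vague topology, and $\dd$ is a bounded metric for weak convergence of their laws.

There is a natural uniform measure on boundary conditions. Let $U$ belong to the Circular Orthogonal Ensemble (COE) of size $m$. Its law is the unique probability measure on symmetric unitary matrices that is invariant under $U\mapsto ZUZ^T$ for all unitary $Z$. The real symmetric matrix
\begin{equation}\label{eq:cauchy}
C=i(1+U)(1-U)^{-1}
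\end{equation}
is called a \emph{Cauchy matrix}. Its density is proportional to $\det(1+C^2)^{-(m+1)/2}$, and a uniformly chosen eigenvalue of $C$ has the standard Cauchy law. The ensemble $B^0+\varepsilon C$ has full support, and it concentrates at $B^0$ as $\varepsilon\downarrow0$.

Our first theorem concerns the following class of potentials. It contains the Cauchy distribution, which is also the explicit example in \cite{AW06}.
\begin{enumerate}
\item[] {\bf Assumption A2:} $V_x=W_x+\gamma\xi_x$ with $\gamma>0$, where the $W_x$ are bounded and identically distributed, the $\xi_x$ are standard Cauchy, and all these variables are independent.
\end{enumerate}
Under A2 the density of states is the convolution of a probability measure with a Cauchy density \cite{Ll}. It is therefore smooth and strictly positive.

\begin{theorem}[GOE statistics for generic boundary conditions]\label{thm:main}
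Let $\mathbb G=\Z^d$ and $\Lambda_L=[-L,L]^d\cap\Z^d$, and assume {\bf A2}. Let $B_L^0$ be non-random boundary conditions with $\sup_L\|B_L^0\|<\infty$. Fix $\varepsilon>0$ and put $B_L=B_L^0+\varepsilon C_L$, where $C_L$ is a Cauchy matrix independent of $V$. Then at every regular energy $E$,
\begin{equation}\label{eq:quenched}
\dd\big(\mathcal P_L^{E,B_L},\,\Sine(n(E))\big)\longrightarrow0\qquad\text{in probability}.
\end{equation}
\end{theorem}

In \eqref{eq:quenched} the boundary condition is chosen first, and the level statistics is then generated by the potential. The randomness of $B_L$ only serves to say that most choices work. It can be removed altogether.

\begin{corollary}\label{cor:det}
In the setting of Theorem~\ref{thm:main}, let the spectrum of $H$ be almost surely purely ac in a bounded Borel set $I$. Then there are non-random boundary conditions $B_L=B_L^0+B_L'+B_L''$, with $\|B'_L\|\to0$ and $\rank B_L''=o(|\partial\Lambda_L|)$, such that
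\[
\int_I\dd\big(\mathcal P_L^{E,B_L},\,\Sine(n(E))\big)\,dE\longrightarrow0 .
\]
\end{corollary}

No choice of boundary condition produces level repulsion at localized energies. The next statement is a routine consequence of \cite{Min}, included to complete the comparison. Its proof is in Appendix~\ref{app}.

\begin{proposition}[The localized regime]\label{prop:loc}
Let $\Lambda_L$ be cubes in $\Z^d$, and let $V_0$ have a bounded density. Let the integrated density of states have a positive derivative $n(E)$ at $E$. Suppose that for some $s\in(0,1)$ and $a,c>0$,
\begin{equation}\label{eq:fm}
\E\big[|(H_\Lambda-z)^{-1}_{xy}|^s\big]\le a\,e^{-c|x-y|}
\end{equation}
for all cubes $\Lambda$, all $x\in\Lambda$ and $y\in\partial\Lambda$, and all $z$ near $E$ with $\Im z>0$. Then for every sequence of boundary conditions independent of the potential in $\Lambda_L$, the process $\mu_L^{E,B_L}$ converges in law to the Poisson process of intensity $n(E)$.
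\end{proposition}

\subsection{The boundary conditions supplied by the exterior}

For general potentials and graphs we let the infinite system select the ensemble. Put $z=E+i/N$. The Schur complement formula gives
\begin{equation}\label{eq:schur}
\one_\Lambda G(z)\one_\Lambda=(H_\Lambda+\Xi-z)^{-1},\qquad
\Xi=-\one_\Lambda A\one_{\Lambda^c}(H_{\Lambda^c}-z)^{-1}\one_{\Lambda^c}A\one_\Lambda .
\end{equation}
The matrix $\Xi$ is supported on $\partial\Lambda$. It has the form $\Xi=X-iY$, with $X,Y$ real symmetric and $Y\ge0$. To any such matrix we associate the random boundary condition
\begin{equation}\label{eq:B}
B=X+Y^{1/2}CY^{1/2},
\end{equation}
where $C$ is an independent Cauchy matrix. This is the matrix analogue of the harmonic measure on $\R$ seen from a point of the lower half plane. When $\Xi$ is given by \eqref{eq:schur}, we call \eqref{eq:B} the \emph{exterior ensemble} at $E$. It is independent of the potential in $\Lambda$.

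To hold the boundary condition fixed we use a mild condition, which the uniform and Gaussian laws satisfy.
\begin{enumerate}
\item[] {\bf Assumption A3:} On some open interval the law of $V_0$ has a smooth, strictly positive density.
\end{enumerate}

\begin{theorem}[General potentials and graphs]\label{thm:ext}
Assume {\bf A1} and let $E$ be regular. Let $\Lambda_L\subset\mathbb G$ be any finite sets with $|\Lambda_L|\to\infty$, and draw $B_L$ from the exterior ensemble at $E$. Then $\mu_L^{E,B_L}$ converges in law to $\Sine(n(E))$.

If {\bf A3} holds, then \eqref{eq:quenched} holds as well. In particular, $\mathcal P_L^{E,B_L}\to\Sine(n(E))$ for some non-random sequence of boundary conditions.
\end{theorem}

\begin{theorem}[Gaussian eigenfunctions]\label{thm:wave}
In the setting of Theorem~\ref{thm:main} or \ref{thm:ext}, let $\psi_1,\psi_2,\dots$ be real normalized eigenfunctions of $H_{\Lambda_L}^{B_L}$, ordered by $|E_j-E|$. Put
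\[
R_L=(H_{\Lambda_L}+\Xi_L-E-i/N)^{-1},
\]
where $\Xi_L=B_L^0-i\varepsilon\one_{\partial\Lambda_L}$ in the first case and $\Xi_L$ is given by \eqref{eq:schur} in the second. On an enlarged probability space there are fields $\Phi_1,\Phi_2,\dots$ which, given $V$, are independent centered Gaussian with covariance $\Im R_L$, and for each fixed $j$
\[
\min_\pm\big\|\psi_j\pm(\pi n(E)N)^{-1/2}\Phi_j\big\|_2\longrightarrow0\qquad\text{in probability}.
\]
\end{theorem}

We add some comments.
\begin{enumerate}
\item Theorem~\ref{thm:ext} applies to the Anderson model on $\Z^d$, $d\ge3$, with weak uniform disorder, on the interval of purely ac spectrum constructed in \cite{OA3}. It also applies to any other regular energy, at any disorder.
\item On the regular tree it applies in the ac regimes of \cite{Kl,AW13,AL}, which reach far beyond weak disorder. One may take for $\Lambda_L$ the finite trees of \cite{AW06}. The intensity $n(E)$ is then the density of states of the infinite tree, not that of the canopy graph. Comparison with \cite{AW06} shows that Theorem~\ref{thm:ext} cannot hold for all boundary conditions.
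\item Under A2, ac spectrum on $\Z^d$ is expected for $d\ge3$ and weak disorder. We do not know of a published proof, since \cite{OA3} treats the uniform law. Theorem~\ref{thm:main} is the implication asserted by the conjecture.
\end{enumerate}

The idea that extended states are recognized by their response to boundary conditions goes back to Edwards and Thouless \cite{ET}. The invariance of the Cauchy ensemble under fractional linear maps is classical \cite{Hua,Br}. Its scalar version is discussed in \cite{AW15}. Borodin and Olshanski \cite{BO} obtained the sine process from the reciprocals of the large eigenvalues of complex Hermitian Cauchy matrices. Section~\ref{sec:crit} combines these ideas into a criterion for GOE statistics. The remaining sections derive that criterion from the spectral type and then remove the average over the boundary condition.

\section{A condition for GOE statistics}\label{sec:crit}

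We use three standard facts about the COE and the process $\Sine$ \cite{Me}.
\begin{enumerate}
\item A COE matrix has the form $O\,\mathrm{diag}(e^{i\theta_j})O^T$, with $O$ Haar distributed on the orthogonal group and independent of the angles $\theta_j\in(-\pi,\pi]$.
\item As $m\to\infty$, the points $m\theta_j/2\pi$ converge in law to $\Sine(1)$.
\item The process $\Sine$ has correlation functions of all orders, given by Pfaffians of a translation invariant kernel that vanishes at infinity. It is therefore simple, and mixing under translations.
\end{enumerate}

The following criterion involves only the open system, in which the boundary condition is replaced by the absorbing term $\Xi$.

\begin{theorem}[Condition for GOE statistics]\label{thm:crit}
Let $H_L$ be real symmetric $N\times N$ matrices, with $N\to\infty$. Let $\Xi_L=X_L-iY_L$, where $X_L$ and $Y_L\ge0$ are real symmetric and supported on $m$ coordinates. These matrices may be random. Suppose that $R_L=(H_L+\Xi_L-E-i/N)^{-1}$ satisfies, in probability,
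\begin{equation}\label{eq:crit}
N^{-1}\Tr\Im R_L\to\pi n>0,\qquad N^{-1}\|R_L\|_{\HS}\to0 .
\end{equation}
Let $B_L$ be given by \eqref{eq:B}, and let $E_j,\psi_j$ be the eigenvalues and normalized eigenvectors of $H_L+B_L$. Then:
\begin{enumerate}
\item The process $\sum_j\delta_{N(E_j-E)}$ converges in law to $\Sine(n)$.
\item The conclusion of Theorem~\ref{thm:wave} holds, with $n(E)=n$ and with conditioning on $(H_L,\Xi_L)$.
\item Let $\Theta_L$ be real symmetric and uniformly bounded, with $(H_L,\Xi_L,\Theta_L)$ independent of $C$. Then for each $K>0$, in probability,
\[
\max_{N|E_j-E|\le K}\left|\langle\psi_j,\Theta_L\psi_j\rangle-\frac{\Tr\Theta_L\Im R_L}{\pi nN}\right|\longrightarrow0 .
\]
\end{enumerate}
\end{theorem}

\subsection{The law of the Green function}

\begin{lemma}\label{lem:mob}
Fix $H$ and $\Xi=X-iY$, and suppose that $\widehat R=(H+\Xi-E)^{-1}$ exists. Then there is a non-random real $N\times m$ matrix $F$, with $FF^T=\Im\widehat R$, such that almost surely
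\begin{equation}\label{eq:mob}
(H+B-E)^{-1}=\Re\widehat R-FC'F^T ,
\end{equation}
where $C'$ is again a Cauchy matrix.
\end{lemma}

\begin{proof}
Let $J$ be $Y^{1/2}$ followed by the inclusion $\R^m\subset\R^N$. Then $B=\Xi+J(C+i)J^T$. The matrix $\widehat R$ is complex symmetric, and
\begin{equation}\label{eq:ward}
\Im\widehat R=\widehat R^*JJ^T\widehat R=\widehat RJJ^T\widehat R^* .
\end{equation}
Put $S=1+2iJ^T\widehat RJ$. By \eqref{eq:ward}, $S$ is a symmetric unitary matrix and
\begin{equation}\label{eq:real}
S^*J^T\widehat R=J^T(\widehat R-2i\Im\widehat R)=J^T\widehat R^* .
\end{equation}
Write $S=ZZ^T$ with $Z$ unitary, and define $U'$ by $U=ZU'Z^T$. Then $U'$ is a COE matrix. Let $C'$ be associated with it by \eqref{eq:cauchy}. Since $C+i=2i(1-U)^{-1}$,
\[
\big((C+i)^{-1}+J^T\widehat RJ\big)^{-1}=2i(S-U)^{-1}=\overline Z(C'+i)\overline Z^{\,T}.
\]
With $F=\widehat RJ\overline Z$, the Woodbury identity now gives
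\[
(H+B-E)^{-1}=\widehat R-F(C'+i)F^T .
\]
The transpose of \eqref{eq:real} reads $\widehat RJ\overline S=\overline{\widehat R}J$. Hence $\overline F=\widehat RJ\overline SZ=F$, so $F$ is real. By \eqref{eq:ward}, $FF^T=FF^*=\Im\widehat R$, and \eqref{eq:mob} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:crit}}

By conditioning and passing to subsequences, we may assume that $H_L,\Xi_L,\Theta_L$ are non-random. We drop the index $L$ and put $\tau=\pi n$.

\medskip\noindent\emph{Passing to real energy.} Since $\|R\|=o(N)$, the inverse $\widehat R=R(1+iR/N)^{-1}$ exists for large $L$, and
\begin{equation}\label{eq:hat}
\|\widehat R\|_{\HS}=o(N),\qquad
\|\widehat R-R\|_1\le N^{-1}\|\widehat R\|_{\HS}\|R\|_{\HS}=o(N).
\end{equation}
Let $F$ be as in Lemma~\ref{lem:mob} and put $Q=F^TF/N$. Then
\begin{equation}\label{eq:Q}
\Tr Q\to\tau,\qquad \Tr Q^2\to0 .
\end{equation}
In particular $m\ge(\Tr Q)^2/\Tr Q^2\to\infty$.

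Write $-C'=\sum_jc_jo_jo_j^T$, where $c_j=\cot(\theta_j/2)$ and $|c_1|\ge|c_2|\ge\cdots$. The $o_j$ are the columns of a Haar orthogonal matrix $O$, independent of the $c_j$. The numbers $1/(N(E_j-E))$ are the eigenvalues of
\begin{equation}\label{eq:M}
M:=N^{-1}(H+B-E)^{-1}=N^{-1}\Re\widehat R+\sum_{j=1}^m\frac{c_j}{m}\,v_jv_j^T,
\qquad v_j=\sqrt{m/N}\,Fo_j .
\end{equation}
The first term tends to zero in norm.

For a fixed real symmetric $m\times m$ matrix $T$, with $m\ge2$, we have
\begin{equation}\label{eq:haar}
\E\Big[\big((O^TTO)_{jk}-\delta_{jk}\,m^{-1}\Tr T\big)^2\Big]\le 2m^{-2}\Tr T^2 .
\end{equation}
Indeed, if $T_0$ is the traceless part of $T$, orthogonal invariance forces the covariance of the entries $(a,b)$ and $(c,d)$ of $O^TT_0O$ to equal
\[
\frac{\Tr T_0^2}{(m-1)(m+2)}\Big(\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}-\frac2m\delta_{ab}\delta_{cd}\Big).
\]

\medskip\noindent\emph{The large terms.} Fix $\delta>0$ and let $\mathcal K=\{j:|c_j|>\delta m\}$. A uniformly chosen $c_j$ is standard Cauchy, so $\E|\mathcal K|\le2/(\pi\delta)$. For the same reason $|c_1|/m$ is tight.

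Apply \eqref{eq:haar} to $T=F^T\Theta F/N$, for which $\Tr T^2\le\|\Theta\|^2\Tr Q^2$. Together with \eqref{eq:hat} this gives, in probability,
\begin{equation}\label{eq:gram}
\max_{j,k\in\mathcal K}\big|\langle v_j,\Theta v_k\rangle-\delta_{jk}N^{-1}\Tr\Theta\Im R\big|\to0 .
\end{equation}
The case $\Theta=1$ shows that there are orthonormal vectors $u_j$, $j\in\mathcal K$, with $\|v_j-\sqrt\tau u_j\|\to0$. The terms of \eqref{eq:M} with $j\in\mathcal K$ therefore differ by $o(1)$, in norm and in probability, from
\[
M_\delta:=\sum_{j\in\mathcal K}\frac{\tau c_j}{m}\,u_ju_j^T .
\]

\medskip\noindent\emph{The remaining terms.} Put $C_\delta=\sum_{j\notin\mathcal K}c_jo_jo_j^T$. The remaining terms of the sum in \eqref{eq:M} have Hilbert--Schmidt norm $\|Q^{1/2}C_\delta Q^{1/2}\|_{\HS}$. We split $C_\delta$ into its scalar part and its traceless part $C_\delta^0$.

The variable $m^{-1}\Tr C'$ is standard Cauchy. To see this, note that for fixed $U'$ the function
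\[
w\mapsto \frac im\Tr\,(1+wU')(1-wU')^{-1}
\]
maps the unit disc into the upper half plane, is real on the unit circle, and sends $0$ to $i$. It therefore maps the uniform measure on the circle to the standard Cauchy law. Moreover $wU'$ has the law of $U'$ when $|w|=1$.

Subtracting the terms with $j\in\mathcal K$, we see that $m^{-1}\Tr C_\delta$ is tight for each $\delta$. The scalar part thus contributes $|m^{-1}\Tr C_\delta|\,\|Q\|_{\HS}$, which tends to zero in probability.

For the traceless part, apply \eqref{eq:haar} in an eigenbasis of $Q$, conditionally on the $c_j$. This gives
\[
\E\|Q^{1/2}C_\delta^0Q^{1/2}\|_{\HS}^2\le2(\Tr Q)^2m^{-2}\,\E\Tr C_\delta^2
\le\frac{2(\Tr Q)^2}{m}\int_{-\delta m}^{\delta m}\frac{c^2\,dc}{\pi(1+c^2)}\le\frac{4\delta}{\pi}(\Tr Q)^2 .
\]
We have shown that for every $\kappa>0$,
\begin{equation}\label{eq:close}
\lim_{\delta\downarrow0}\limsup_{L\to\infty}\Pp\big(\|M-M_\delta\|>\kappa\big)=0 .
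\end{equation}

\medskip\noindent\emph{The eigenvalues.} For $f\in C_c(\R)$ put $g(t)=f(1/t)$ and $g(0)=0$. This function is uniformly continuous and vanishes on some interval $[-a,a]$. Let $\omega$ be its modulus of continuity. If $\tau\delta<a/2$ and $\|M-M_\delta\|\le\kappa<a/2$, Weyl's inequality gives
\[
\Big|\Tr g(M)-\sum_jg(\tau c_j/m)\Big|\le\omega(\kappa)\,\#\{j:\tau|c_j|/m>a/2\}.
\]
The count on the right is tight and does not depend on $\delta$. Hence, in probability,
\[
\sum_jf\big(N(E_j-E)\big)-\sum_jf\Big(\frac m\tau\tan\frac{\theta_j}2\Big)\longrightarrow0 .
\]
The points $\frac m\tau\tan\frac{\theta_j}2$ converge in law to $\Sine(\tau/\pi)$. This proves the first assertion.

\medskip\noindent\emph{The eigenvectors.} An eigenvector $\psi_j$ with $N|E_j-E|\le K$ lies within $K\|M-M_\delta\|$ of the range of $M_\delta$. The third assertion therefore follows from \eqref{eq:gram} and \eqref{eq:close}.

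The points of $\Sine$ almost surely have distinct absolute values. By \eqref{eq:close} and the perturbation theory of simple eigenvalues, $\psi_j$ is within $o(1)$ of $\pm v_j/\sqrt\tau$ for each fixed $j$. Construct $O$ by Gram--Schmidt orthogonalization of independent standard Gaussian vectors $g_1,g_2,\ldots\in\R^m$. Then $\sqrt m\,o_j$ is a linear combination of $g_1,\dots,g_j$, whose coefficients tend to $(0,\dots,0,1)$ in probability. Since $\E\|Fg_k\|^2=O(N)$, we get $\|v_j-N^{-1/2}Fg_j\|\to0$.

The vectors $Fg_j$ are independent Gaussians with covariance $\Im\widehat R$. Write $Fg_j=(\Im\widehat R)^{1/2}g_j'$, with $g'_j$ independent standard Gaussian vectors in $\R^N$, and put $\Phi_j=(\Im R)^{1/2}g'_j$. The Powers--St{\o}rmer inequality and \eqref{eq:hat} give
\[
\E\|Fg_j-\Phi_j\|^2\le\|\Im\widehat R-\Im R\|_1=o(N).
\]
This proves the second assertion.\qed

\section{The Green function at a regular energy}\label{sec:green}

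In this section we assume A1 and fix a regular energy $E$. By \eqref{eq:reg} and Scheff\'e's lemma,
\begin{equation}\label{eq:L1}
\Im G_{00}(E+i\eta)\to\Im G_{00}(E+i0)\qquad\text{in }L^1(\Pp).
\end{equation}
In particular these variables are uniformly integrable along every sequence $\eta\downarrow0$. By transitivity the same holds at every site, uniformly in the site.

\subsection{Off-diagonal decay}

The mere existence of the boundary value, combined with the independence of the potential, forces the Green function to decay.

\begin{lemma}\label{lem:decay}
$G_{0y}(E+i\eta)\to0$ in probability as $\eta\downarrow0$ and $\dist(0,y)\to\infty$ jointly.
\end{lemma}

\begin{proof}
Let $G'$ be the resolvent after $V_y$ is replaced by an independent copy $V'_y$. Given $\kappa>0$, choose a function $f$ of finitely many potential values such that
\[
\Pp\big(|G_{00}(E+i\eta)-f|>\kappa\big)<\kappa\qquad\text{for all small }\eta .
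\]
This is possible because $G_{00}(E+i\eta)$ converges in probability. If $y$ is far from $0$, then $f$ does not depend on $V_y$, and the same estimate holds for $G'_{00}$. Hence $G'_{00}-G_{00}\to0$ in probability in the joint limit.

By A1 there is $c>0$ with $\Pp(|V'_y-v|\ge c)\ge c$ for all $v\in\R$. On the event $|V_y'-V_y|\ge c$, the rank-one perturbation formula gives
\[
|G_{0y}|^2=|G'_{00}-G_{00}|\,\big|(V'_y-V_y)^{-1}+G_{yy}\big|\le|G'_{00}-G_{00}|\,(c^{-1}+|G_{yy}|).
\]
Conditioning on $V$, we obtain for every $t>0$
\[
c\,\Pp(|G_{0y}|^2>t)\le\Pp\big(|G'_{00}-G_{00}|\,(c^{-1}+|G_{yy}|)>t\big).
\]
The right side tends to zero, since $G_{yy}$ is tight.
\end{proof}

\subsection{Estimates on the scale of the level spacing}

\begin{proposition}\label{prop:green}
Let $\Lambda=\Lambda_L$ be finite sets with $N\to\infty$. For $K\ge1$ put $z_K=E+iK/N$ and $P_K=\one_\Lambda\Im G(z_K)\one_\Lambda$.
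\begin{enumerate}
\item For fixed $K$ and bounded measurable $\theta$,
\[
\frac1N\sum_{x\in\Lambda}\theta(V_x)\Im G_{xx}(z_K)\to\E\big[\theta(V_0)\Im G_{00}(E+i0)\big]\qquad\text{in }L^1(\Pp).
\]
\item For fixed $K$, $\ N^{-1}\E\|P_K\|\to0$.
\item $N^{-2}\,\E\|\one_\Lambda G(z_1)\one_\Lambda\|_{\HS}^2\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. By \eqref{eq:L1} we may replace $z_K$ by $E+i0$. Each summand can then be approximated in $L^1$, uniformly in $x$, by a bounded function of the potential in a ball of fixed radius around $x$. The average of these approximants has variance $O(1/N)$.

2. Fix $b>0$ and let $D=\{x\in\Lambda:(P_K)_{xx}>b\}$. The norm of a positive matrix is at most the sum of the norms of its two diagonal blocks. On $D$ we bound the norm by the trace. On $\Lambda\setminus D$ all entries are bounded by $b$, and we use the Hilbert--Schmidt norm. This gives
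\[
\frac{\|P_K\|}{N}\le\frac1N\sum_{x\in D}(P_K)_{xx}
+\Big(\frac1{N^2}\sum_{x,y\in\Lambda}\min\{|G_{xy}(z_K)|,b\}^2\Big)^{1/2}.
\]
By uniform integrability, the mean of the first term is small for large $b$, uniformly in $L$. Only $O(N)$ pairs lie within any fixed distance of each other. By Lemma~\ref{lem:decay}, the mean of the second term therefore tends to zero for fixed $b$.

3. We have
\[
G(z_1)=G(z_K)-i\,\frac{K-1}{N}\,G(z_K)G(z_1),\qquad G(z)^*G(z)=\frac{\Im G(z)}{\Im z}.
\]
The second identity gives $\|G(z_K)\one_\Lambda\|_{\HS}^2=(N/K)\Tr P_K$ and $\|\one_\Lambda G(z_K)\|^2=(N/K)\|P_K\|$. Hence
\[
\frac{\|\one_\Lambda G(z_1)\one_\Lambda\|_{\HS}}{N}\le\Big(\frac{\Tr P_K}{KN}\Big)^{1/2}
+\Big(K\,\frac{\|P_K\|}{N}\,\frac{\Tr P_1}{N}\Big)^{1/2}.
\]
By parts 1 and 2, the right side converges in probability to $(\pi n(E)/K)^{1/2}$. As $K$ is arbitrary, the left side tends to zero in probability. Its square is at most $N^{-1}\Tr P_1$, which is uniformly integrable. This gives the assertion.
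\end{proof}

\section{Proof of GOE statistics}

For the exterior ensemble, \eqref{eq:schur} says that $R_L=\one_\Lambda G(E+i/N)\one_\Lambda$. Proposition~\ref{prop:green} thus verifies \eqref{eq:crit}. Theorem~\ref{thm:crit} then yields the first assertion of Theorem~\ref{thm:ext}, and Theorem~\ref{thm:wave} in that case.

It remains to verify \eqref{eq:crit} in the setting of Theorem~\ref{thm:main}, and to remove the average over the boundary condition.

\subsection{Opening an arbitrary boundary condition}

The ensemble $B^0+\varepsilon C$ is \eqref{eq:B} with $\Xi=B^0-i\varepsilon\one_{\partial\Lambda}$. The next proposition therefore gives convergence in law of $\mu_L^{E,B_L}$, and completes the proof of Theorem~\ref{thm:wave}.

\begin{proposition}\label{prop:open}
In the setting of Theorem~\ref{thm:main}, put $z=E+i/N$. Then
\[
R=(H_\Lambda+B^0-i\varepsilon\one_{\partial\Lambda}-z)^{-1}
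\]
satisfies \eqref{eq:crit} with $n=n(E)$.
\end{proposition}

\begin{proof}
Constants may depend on $d,E,\gamma,\varepsilon$ and on the bounds for $W$ and $B^0$, but not on $L$. We write $\one_\partial$ for $\one_{\partial\Lambda}$.

Each resolvent entry at $z$ is a bounded holomorphic function of $V_y$ in the lower half plane. Averaging over $\xi_y$ therefore replaces $V_y$ by $W_y-i\gamma$, as in \cite{Ll}. This extends to infinite sets of sites by martingale convergence and strong resolvent convergence.

\medskip\noindent\emph{The averaged exterior.} Let $\overline R$ be the conditional expectation of $\one_\Lambda G(z)\one_\Lambda$, given $W$ and $(\xi_x)_{x\in\Lambda}$. Then
\[
\overline R=(H_\Lambda+\overline\Xi-z)^{-1},\qquad
\overline\Xi=-a^T(A_{\Lambda^c}+W-i\gamma-z)^{-1}a,\qquad a=\one_{\Lambda^c}A\one_\Lambda .
\]
(Here the bar denotes this average, not complex conjugation.) The norm of $\overline\Xi$ is bounded.

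Every site outside a cube has at most one neighbor inside it. Hence $\|a\varphi\|\ge\|\varphi\|$ for $\varphi$ supported on $\partial\Lambda$. Since $W$ is bounded, such $\varphi$ satisfy
\[
-\Im\langle\varphi,\overline\Xi\varphi\rangle\ge\gamma\,\|(A_{\Lambda^c}+W-i\gamma-z)^{-1}a\varphi\|^2\ge c\|\varphi\|^2
\]
with $c>0$. It follows that
\begin{equation}\label{eq:flux}
c\,\overline R^*\one_\partial\overline R\le\Im\overline R,\qquad
c\,\overline R\one_\partial\overline R^*\le\Im\overline R .
\end{equation}
By Jensen's inequality and Section~\ref{sec:green}, we have $\E\|\overline R\|_{\HS}^2=o(N^2)$. For the same reason the variables $\Im\overline R_{xx}$ are uniformly integrable, uniformly in $x$ and $L$.

\medskip\noindent\emph{Comparison of the two boundary terms.} Put $\Delta=B^0-i\varepsilon\one_\partial-\overline\Xi$. This matrix is supported on $\partial\Lambda$ and has bounded norm. The resolvent identity, applied twice, gives
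\[
R-\overline R=\overline R\one_\partial\,(-\Delta+\Delta R\Delta)\,\one_\partial\overline R .
\]
For $\varphi$ supported on $\partial\Lambda$ we have
\[
\varepsilon\|\one_\partial R\varphi\|^2\le\Im\langle\varphi,R\varphi\rangle\le\|\varphi\|\,\|\one_\partial R\varphi\| .
\]
Thus $\|\one_\partial R\one_\partial\|\le1/\varepsilon$, and $-\Delta+\Delta R\Delta$ has bounded norm. By \eqref{eq:flux},
\[
\|R-\overline R\|_{\HS}\le\mathrm{const}\,\big(\|\Im\overline R\|\,\Tr\Im\overline R\big)^{1/2},
\qquad |R_{xx}-\overline R_{xx}|\le\mathrm{const}\,\Im\overline R_{xx}.
\]
The first bound shows that $\|R\|_{\HS}=o(N)$ in probability, which is the second condition in \eqref{eq:crit}. The second bound shows that the variables $\Im R_{xx}$ are uniformly integrable.

\medskip\noindent\emph{The density.} We must show that $\sigma=N^{-1}\Tr\Im R$ converges in probability to $\pi n(E)$. Fix $r$, and let $x$ be a site whose ball $D$ of radius $r$ lies in $\Lambda\setminus\partial\Lambda$. Write $\E_D$ for the average over the potential in $D$. We claim that, uniformly in the potential outside $D$,
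\begin{equation}\label{eq:local}
\big|\E_D[R_{xx}]-\E[G_{00}(z)]\big|\le e_r,
\end{equation}
where $e_r\to0$ as $r\to\infty$, independently of $L$.

Let $\widetilde R$ be the average of $R$ over the $\xi_y$ with $y\in D$. It has absorption $\gamma$ on $D$, so $|\widetilde R_{yx}|\le1/\gamma$ for $y\in D$. Let $g$ be the resolvent of $A+W-i\gamma$ restricted to the ball $D'$ of radius $r-1$ around $x$. Then
\[
\widetilde R_{xx}-g_{xx}=-\sum_{\substack{y\in D',\ y'\notin D'\\ y\sim y'}}g_{xy}\widetilde R_{y'x}.
\]
By the Combes--Thomas estimate \cite{AWb}, $|g_{xy}|$ decays exponentially in $|x-y|$, at a rate depending only on $\gamma$ and $d$. The right side therefore tends to zero as $r\to\infty$. The same comparison holds with $G(z)$ in place of $R$. Averaging over $W$ in $D$ proves \eqref{eq:local}.

Now resample the potential in $D$, and let $R'$ and $\sigma'$ be the resulting quantities. The difference $R-R'$ has rank at most $|D|$. Hence
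\[
|\sigma-\sigma'|\le|D|\,\frac{\|R\|+\|R'\|}{N}\longrightarrow0
\]
in probability, uniformly in $x$. Let $\phi$ be a Lipschitz function with $|\phi|\le1$. The variable $\sigma'$ has the law of $\sigma$ and does not depend on the original potential in $D$. By uniform integrability, \eqref{eq:local} and \eqref{eq:reg},
\[
\E[\Im R_{xx}\,\phi(\sigma)]=\E[\Im R_{xx}\,\phi(\sigma')]+o(1)
=\pi n(E)\,\E[\phi(\sigma)]+O(e_r)+o(1).
\]
We average this over $x$. The excluded sites near the boundary number $o(N)$, and $\E\Im R_{xx}$ is bounded. Letting $L\to\infty$ and then $r\to\infty$, we obtain
\[
\E\big[(\sigma-\pi n(E))\,\phi(\sigma)\big]\longrightarrow0 .
\]
The choice $\phi(t)=\max\{-1,\min\{1,t-\pi n(E)\}\}$ completes the proof.
\end{proof}

\subsection{Holding the boundary condition fixed}

So far we know that the mean of the random law $\mathcal P_L^{E,B_L}$ converges to $\Sine(n(E))$. We show that the law itself converges. The point is that it is asymptotically translation invariant for each typical $B_L$, and an ergodic process is not a non-trivial mixture of invariant ones.

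\begin{proof}[Proof of \eqref{eq:quenched} in Theorems~\ref{thm:main} and \ref{thm:ext}]
We first choose a bounded Lipschitz function $\theta$ with two properties:
\begin{enumerate}
\item[(a)] The Hellinger distance between the laws of $V_0$ and $V_0+t\theta(V_0)$ is $O(t)$.
\item[(b)] $(\pi n(E)N)^{-1}\sum_x\theta(V_x)\Im(R_L)_{xx}$ converges in probability to a constant $\beta>0$.
\end{enumerate}
For Theorem~\ref{thm:main} take $\theta=1$. Property (a) holds for the Cauchy law and is preserved by convolution. Property (b), with $\beta=1$, is part of Proposition~\ref{prop:open}.

For Theorem~\ref{thm:ext} take a smooth non-zero $\theta\ge0$ with compact support in the interval of A3. Then (a) is clear. Proposition~\ref{prop:green} gives (b), with
\[
\beta=\frac{\E[\theta(V_0)\Im G_{00}(E+i0)]}{\pi n(E)} .
\]
This is positive. Indeed $G_{00}(E+i0)=(V_0-\zeta)^{-1}$ with $\zeta$ independent of $V_0$, and $n(E)>0$ implies $\Pp(\Im\zeta>0)>0$.

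Fix $s>0$. For $0\le t\le s$ and $x\in\Lambda$ put
\[
V^t_x=V_x+\frac tN\,\theta(V_x).
\]
By (a), the laws of $(V^t_x)_{x\in\Lambda}$ and $(V_x)_{x\in\Lambda}$ are at total variation distance $O(N^{-1/2})$. Both families are independent of $B_L$.

Let $E_j(t)$ be the ordered eigenvalues for the potential $V^t$. They are Lipschitz in $t$, and for almost every $t$
\[
N\frac{d}{dt}E_j(t)=\langle\psi_j(t),\theta(V)\psi_j(t)\rangle
=\langle\psi_j(t),\theta(V^t)\psi_j(t)\rangle+O(1/N).
\]
Apply (b) and part 3 of Theorem~\ref{thm:crit}, with $\Theta$ the multiplication by $\theta(V)$. By the total variation bound, the conclusion also holds for $V^t$. Thus for each $t$ and $K$, the right side converges to $\beta$ in probability, uniformly over the $j$ with $N|E_j(t)-E|\le K$.

The derivatives are bounded by $\|\theta\|_\infty$, so we may integrate over $t$ by dominated convergence. For each $K$ we find, in probability,
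\[
\max_{N|E_j(0)-E|\le K}\big|N(E_j(s)-E_j(0))-\beta s\big|\longrightarrow0 .
\]
The number of levels in any such window is tight. For $0\le f\in C_c(\R)$, using the total variation bound once more, we conclude that
\begin{equation}\label{eq:stat}
\E\left|\int\big(e^{-\mu(f)}-e^{-\mu(f(\cdot+\beta s))}\big)\,\mathcal P_L^{E,B_L}(d\mu)\right|\longrightarrow0 .
\end{equation}

The random laws $\mathcal P_L^{E,B_L}$ form a tight family, because their means converge. Let $\mathcal P$ be a subsequential limit in distribution. Its mean is $\Sine(n(E))$. By \eqref{eq:stat}, applied to countable dense sets of $f$ and $s$, the law $\mathcal P$ is almost surely translation invariant. Since $\Sine(n(E))$ is ergodic, it is an extreme point of the set of invariant laws. Hence $\mathcal P=\Sine(n(E))$ almost surely, which proves \eqref{eq:quenched}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:det}]
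Almost every $E\in I$ is regular. By Theorem~\ref{thm:main} and dominated convergence, the mean of
\[
\int_I\dd\big(\mathcal P_L^{E,B_L^0+\varepsilon C_L},\Sine(n(E))\big)\,dE
\]
tends to zero for each $\varepsilon>0$. The same is then true for some sequence $\varepsilon_L\to0$.

Split $\varepsilon_LC_L=B_L'+B_L''$ according to whether its eigenvalues have modulus at most $\sqrt{\varepsilon_L}$ or not. Then $\|B'_L\|\le\sqrt{\varepsilon_L}$ and $\E[\rank B_L'']\le\sqrt{\varepsilon_L}\,m$. Markov's inequality provides a realization of $C_L$ for which both the integral and $m^{-1}\rank B''_L$ tend to zero.
\end{proof}

\appendix

\section{Boundary conditions in the localized regime}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
For $B=0$ the statement is Minami's theorem \cite{Min}. Fix $w$ with $\Im w>0$ and put $z=E+w/N$. Let $G^B$ denote the resolvent of $H^B_{\Lambda_L}$ at $z$. Its entries are bounded by $N/\Im w$.

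Let $\ell=\lceil\log^2L\rceil$, and let $x$ be at distance more than $d(\ell+1)$ from $\partial\Lambda_L$. Denote by $g$ the resolvent of $H_D$, where $D$ is the cube of radius $\ell$ around $x$. The geometric resolvent identity gives, for every $B$,
\[
|G^B_{xx}-g_{xx}|\le\frac{2dN}{\Im w}\sum_{y\in\partial D}|g_{xy}| .
\]
By \eqref{eq:fm}, $\E|G^B_{xx}-G^0_{xx}|^s$ decays faster than any power of $L$. The deterministic bound on the entries gives the same for $\E|G^B_{xx}-G^0_{xx}|$.

For the remaining $o(N)$ sites we use spectral averaging over $V_x$, which is independent of $B$. It gives $\E\Im G^B_{xx}\le\pi\|\varrho\|_\infty$, where $\varrho$ is the density of $V_0$. Therefore
\[
\E\big|\mu_L^{E,B}(\varphi_w)-\mu_L^{E,0}(\varphi_w)\big|\to0,\qquad\varphi_w(t)=\Im(t-w)^{-1}.
\]
The functions $\varphi_w$ span a dense subspace of $L^1(\R)$. By spectral averaging again, both processes have intensity at most $\|\varrho\|_\infty$. The convergence thus extends to all test functions in $C_c(\R)$.
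\end{proof}

\section{Discussion}\label{sec:comments}\label{sec:disc}

Theorem~\ref{thm:crit} is a rigorous form of the Thouless criterion. The second condition in \eqref{eq:crit} says that a particle leaves the open region in a time much shorter than $N$, the inverse level spacing. Section~\ref{sec:green} shows that purely ac spectrum guarantees this, whatever the shape of the region. On a tree the particle leaves through the canopy. The Poisson statistics found in \cite{AW06} arises when it is sent back along the branch on which it arrived.

Our results stop short of the conjecture for local boundary conditions. In Theorem~\ref{thm:main}, $\varepsilon$ may tend to zero slowly, but it may not be zero. A generic boundary condition redistributes the outgoing wave over the whole boundary, and the proof relies on this. For a Dirichlet cube or a torus one would also have to show that the medium mixes its own states, so that the closed region does not split into weakly coupled parts. We do not know how to derive that from the spectral type.

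The Cauchy component in Theorem~\ref{thm:main} is used in Proposition~\ref{prop:open}, where it makes the averaged exterior uniformly absorbing. We expect that theorem to hold for all bounded densities. Theorem~\ref{thm:ext} needs no such component, but its boundary conditions depend on the energy.

\end{document}
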